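\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Contact Loci and Roots of Bernstein--Sato Polynomials}
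\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent The contact loci of a polynomial consist of the arcs along which it vanishes to a given order. Their codimensions grow linearly on arithmetic progressions, and the slopes give the remarkable poles of the motivic zeta function. We prove the strong monodromy conjecture for these poles, for every polynomial in any number of variables. This solves a problem of Budur, de Lorenzo Poza, Shi and Zuo. We extend the result to arcs with prescribed monodromy in a finite cover. The proof degenerates a twisted de Rham complex to a Koszul complex, and finds fixed points over a log canonical model.
\end{abstract}

\section{Introduction}
The monodromy conjecture links the arcs on a hypersurface to the differential equations satisfied by the powers of its equation. Fix a nonconstant polynomial $f \in \C[x_1, \ldots, x_n]$, with zero set $V(f)$ and complement $U = \C^n \setminus V(f)$. Let $\cD$ be the Weyl algebra. The \emph{Bernstein--Sato polynomial} $b_f$ is the monic polynomial $b$ of least degree such that
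\begin{equation} \label{eq:bernstein}
b(s) \, f^s \, = \, \mathcal{P} \bullet f^{s+1} \qquad \text{for some } \mathcal{P} \in \cD[s].
\end{equation}
Allowing denominators in $\mathcal{P}$ which do not vanish at a point $x$ gives the local version $b_{f,x}$. It divides $b_f$. An \emph{arc} is an element $\gamma \in \C[\![t]\!]^n$. For a closed subvariety $S \subset V(f)$ and an integer $m \geq 1$, the $m$-th \emph{contact locus} is
\begin{equation} \label{eq:contact}
\cX_m(S) \, = \, \{ \, \gamma \in \C[\![t]\!]^n \, : \, \gamma(0) \in S, \ \ord_t f(\gamma(t)) = m \, \}.
\end{equation}
This is a condition on finitely many Taylor coefficients, so $\cX_m(S)$ has a codimension. We set it to $\infty$ for the empty set. The generating series of the motivic volumes of the sets \eqref{eq:contact} is the \emph{motivic zeta function} \cite{DL98}. Its global version uses $S = V(f)$, and its local version uses $S = \{x\}$. The \emph{strong monodromy conjecture} of Igusa, Denef and Loeser asserts that all poles of these series are roots of $b_f$ and $b_{f,x}$, respectively.

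The conjecture holds for special classes of polynomials, such as plane curves \cite{Loeser88} and hyperplane arrangements \cite{DY}. For arbitrary $f$ and $n$, much less is known. The largest pole is minus the \emph{log canonical threshold}, and this is a root \cite[Theorem 10.6]{Kollar97}. Poles of order $n$ are roots by work of Nicaise and Xu \cite{NX}, and poles of order $n-1$ by a recent theorem of Esterov \cite{Esterov}. A basic difficulty is that most candidate poles cancel.

Budur, de Lorenzo Poza, Shi and Zuo \cite{BLSZ} found a set of candidates which cannot cancel, because they are visible in the top-dimensional parts of the contact loci. We use the description in terms of \eqref{eq:contact} as our definition: a real number $r$ is \emph{remarkable} for $(f,S)$ if
\begin{equation} \label{eq:remarkable}
r \, = \, \lim_{j \to \infty} \, \frac{\codim \cX_{m_j}(S)}{m_j} \qquad \text{for some sequence } m_j \to \infty.
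\end{equation}
There are finitely many such numbers, and they can be read off from any log resolution (Section \ref{sec:2}). The smallest one is the log canonical threshold along $S$. It is left open in \cite{BLSZ} whether the poles $-r$ are roots of $b_f$, and even whether they give monodromy eigenvalues. Our main result answers both questions.

\begin{theorem} \label{thm:main}
If $r$ is remarkable for $(f,S)$, then $-r$ is a root of $b_{f,x}$ for some $x \in S$. In particular, $b_f(-r) = 0$, and $\exp(-2 \pi \sqrt{-1}\, r)$ is an eigenvalue of the Milnor monodromy of $f$ at some point of $V(f)$.
\end{theorem}

The last assertion follows from the first by the theorem of Malgrange and Kashiwara \cite{Kashiwara83,Malgrange}. There is no assumption on the singularities of $f$ or on the order of the pole. We make no claim about multiplicities of roots, or about the other poles.

The class of $\ord_t f(\gamma)$ modulo $e$ is the monodromy of the cover $z^e = f$ along the punctured arc $\gamma$. Our proof works for any finite cover. Let $U' \to U$ be a torsor under a finite group $G$, and let $g \in G$. We write $\cX_m(S,g) \subset \cX_m(S)$ for the arcs whose monodromy is conjugate to $g$, in the sense of Definition \ref{def:monodromy}, and we set
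\begin{equation} \label{eq:rSg}
r(S,g) \, = \, \liminf_{m \to \infty} \, \frac{\codim \cX_m(S,g)}{m}.
\end{equation}

\begin{theorem} \label{thm:cover}
If $r(S,g)$ is finite, then $-r(S,g)$ is a root of $b_{f,x}$ for some $x \in S$.
\end{theorem}

This produces roots which Theorem \ref{thm:main} does not see (Example \ref{ex:twofactors}). It also has a $p$-adic counterpart (Corollary \ref{cor:padic}).

The proof has two ingredients. To state them, let $\rho: Y \to \C^n$ be a log resolution of $f$. Its boundary divisors $D_i$ carry the usual numerical data $(N_i, \nu_i)$, recalled in \eqref{eq:data}. The first ingredient is a positivity criterion for the candidate $-\nu_i/N_i$ to be a root.

\begin{theorem} \label{thm:ample}
Let $A = \sum_i c_i D_i$ be a $\rho$-ample $\Q$-divisor with $c_i \leq \nu_i$ for all $i$. If $c_0 = \nu_0$ for a component $D_0$, then $-\nu_0/N_0$ is a root of $b_{f,x}$ for every $x \in \rho(D_0)$.
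\end{theorem}

The strategy of detecting a root by the residue of the volume form along $D_0$ is due to Loeser \cite{Loeser88,Loeser90}, and it also underlies \cite{Esterov}. In higher dimension, it runs into \emph{resonance}: some of the numbers $\nu_i - N_i \nu_0/N_0$ may be integers. For arrangements, Davis and Yang overcame this with multivariate $V$-filtrations \cite{DY}. We work with a logarithmic twisted de Rham complex on $Y$, and control it through the Koszul complex of its critical equations. This needs no hypothesis on resonance. The degeneration $\delta \dd + \omega \wedge \leadsto \omega \wedge$ that we use appears in \cite[Section 3]{MT} for likelihood functions on very affine varieties.

Theorem \ref{thm:ample} applies to the boundary divisors of the \emph{log canonical model} $Z \to \C^n$ of the pair $(\C^n, V(f))$. Such models were brought to the study of poles by Veys \cite{Veys}, see also \cite{NX,Xu}. The second ingredient places the numbers \eqref{eq:rSg} on this model.

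\begin{theorem} \label{thm:model}
If $r(S,g)$ is finite, then it equals $\nu_0/N_0$ for a boundary divisor of $Z$ whose image in $\C^n$ meets $S$.
\end{theorem}

We derive this from the Lefschetz fixed point theorem for coherent sheaves. The argument builds on the Koll\'ar--Shokurov connectedness principle \cite[Section 7]{Kollar97}, and on Koll\'ar's use of it to find invariant subvarieties in degenerations of Fano varieties \cite{KollarAx}.

Here is an outline. Section \ref{sec:2} expresses $r(S,g)$ in terms of the fixed points of $g$ above a log resolution, and reduces Theorem \ref{thm:main} to Theorem \ref{thm:cover}. Section \ref{sec:3} sets up the degeneration and proves Theorem \ref{thm:ample}. In Section \ref{sec:4}, we prove Theorem \ref{thm:model} and deduce Theorems \ref{thm:main} and \ref{thm:cover}. Section \ref{sec:5} contains examples and the $p$-adic statement.

\section{Contact loci and monodromy} \label{sec:2}
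A \emph{log resolution} of $f$ is a projective morphism $\rho: Y \to \C^n$ from a smooth variety which is an isomorphism over $U$, and for which $D = \rho^{-1}(V(f))_{\rm red} = \sum_{i \in J} D_i$ has simple normal crossings. We use the same symbols for functions and forms on $\C^n$ and for their pullbacks. With $\dd x = \dd x_1 \wedge \cdots \wedge \dd x_n$, the numerical data of $\rho$ are the positive integers given by
\begin{equation} \label{eq:data}
\dv (f) \, = \, \sum_{i \in J} N_i \, D_i, \qquad \dv(\dd x) \, = \, \sum_{i \in J} (\nu_i - 1) \, D_i.
\end{equation}
We call $\nu_i/N_i$ the \emph{ratio} of $D_i$. For $I \subset J$, the stratum $D_I^\circ$ consists of the points which lie on $D_i$ exactly for $i \in I$.

Let $U' \to U$ be an \'etale $G$-torsor. It need not be connected. An arc along which $f$ has finite order is a $\C(\!(t)\!)$-point of $U$.

\begin{definition} \label{def:monodromy}
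Let $e = |G|$ and $\zeta = \exp(2 \pi \sqrt{-1}/e)$. An arc $\gamma$ has \emph{monodromy} $g \in G$ if $\gamma(u^e)$ lifts to a $\C(\!(u)\!)$-point $\gamma'$ of $U'$ with $\gamma'(\zeta u) = g \cdot \gamma'(u)$.
\end{definition}

This determines $g$ up to conjugation. For the \emph{Kummer cover} $z^e = f$, an arc in $\cX_m(S)$ has monodromy $\zeta^m$.

Let $Y'$ be the normalization of $Y$ in $U'$. The group $G$ acts on it. We set
\[ \Phi_g \, = \, \{ \, y \in D \, : \, \text{some point of $Y'$ above $y$ is fixed by $g$} \, \}. \]
This set has a simple local description. The complement of $D$ in a small polydisc around $y \in D_I^\circ$ has fundamental group $\Z^I$. Over it, the torsor is given by a homomorphism $\chi_y: \Z^I \to G$, whose conjugacy class is locally constant along $D_I^\circ$. The points of $Y'$ above $y$ correspond to the connected components of this local torsor. Their stabilizers are the conjugates of $\chi_y(\Z^I)$. Since $\chi_y(k)$ depends only on $k$ modulo $e$, we find that
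\begin{equation} \label{eq:Phi}
y \in \Phi_g \quad \Longleftrightarrow \quad \chi_y(k) \text{ is conjugate to $g$ for some } k \in \Z_{>0}^I.
\end{equation}
An arc on $Y$ with origin $y$ and order $k_i$ along $D_i$ has monodromy $\chi_y(k)$. Indeed, the local torsor is trivialized by adjoining $e$-th roots of the equations of the $D_i$.

\begin{proposition} \label{prop:formula}
The number $r(S,g)$ is finite if and only if $\Phi_g$ meets $\rho^{-1}(S)$. In that case,
\begin{equation} \label{eq:formula}
r(S,g) \, = \, \min \, \{ \, \nu_i/N_i \, : \, D_i \cap \Phi_g \cap \rho^{-1}(S) \neq \emptyset \, \},
\end{equation}
and $\codim \cX_m(S,g) \geq r(S,g) \cdot m$ for all $m$.
\end{proposition}
\begin{proof}
Each arc in $\cX_m(S)$ lifts uniquely to $Y$. Fix $k \in \Z_{>0}^I$ and a nonempty locally closed set $\Gamma \subset D_I^\circ$. Consider the arcs whose lift has origin in $\Gamma$ and orders $k$ along the $D_i$. They have order $\sum_i k_i N_i$ along $f$. By the change of variables formula, see \cite[Lemma 3.4]{DL99} and \cite[Theorem 2.1]{ELM}, they form a cylinder of codimension
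\begin{equation} \label{eq:codim}
\sum_{i \in I} k_i \nu_i \, + \, \codim(\Gamma, D_I^\circ).
\end{equation}
The set $\cX_m(S,g)$ is a finite union of such cylinders. Here $\Gamma$ is the intersection of $\rho^{-1}(S)$ with a connected component of $D_I^\circ$, on which $\chi_y(k)$ is conjugate to $g$. By \eqref{eq:Phi}, we have $\Gamma \subset \Phi_g$. If $\Phi_g$ misses $\rho^{-1}(S)$, all $\cX_m(S,g)$ are therefore empty. Otherwise, \eqref{eq:codim} is at least $r m$, where $r$ is the minimum in \eqref{eq:formula}.

Conversely, let $y \in D_0 \cap \Phi_g \cap \rho^{-1}(S)$ with $\nu_0/N_0 = r$, and choose $k$ as in \eqref{eq:Phi}. Adding multiples of $e$ to $k_0$ does not change the monodromy. This gives infinitely many $m$ with $\codim \cX_m(S,g) \leq r m + O(1)$.
\end{proof}

\begin{corollary} \label{cor:kummer}
Let $e$ be a common multiple of the $N_i$. The remarkable numbers of $(f,S)$ are the finite numbers among the $r(S,\zeta^\ell)$, $\ell \in \Z/e\Z$, for the Kummer cover $z^e = f$.
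\end{corollary}
\begin{proof}
For $m \equiv \ell$ modulo $e$ we have $\cX_m(S) = \cX_m(S,\zeta^\ell)$. If $r(S,\zeta^\ell) = \infty$, these sets are empty. Otherwise, in the last step of the previous proof, we may add any multiple of $e/N_0$ to $k_0$. This reaches all large $m \equiv \ell$. Hence $\codim \cX_m(S) = r(S,\zeta^\ell) \cdot m + O(1)$ on this progression. Any sequence as in \eqref{eq:remarkable} has a subsequence in one progression.
\end{proof}

For the cover in Corollary \ref{cor:kummer}, the set $\Phi_{\zeta^\ell}$ is the union of the strata $D_I^\circ$ for which $\gcd(N_i : i \in I)$ divides $\ell$. So \eqref{eq:formula} depends only on the combinatorics of the resolution.

\begin{example}[$n = 2$] \label{ex:curve}
Let $f = (x_2^2 - x_1^3)^2 - 4 x_1^5 x_2 - x_1^7$ and $S = \{0\}$. This curve is parametrized by $(t^4, t^6 + t^7)$. Its minimal resolution over the origin has five exceptional curves, and we write $D_6$ for the strict transform:
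\[ \begin{array}{c|cccccc}
 & D_1 & D_2 & D_3 & D_4 & D_5 & D_6 \\ \hline
N_i & 4 & 6 & 12 & 13 & 26 & 1 \\
\nu_i & 2 & 3 & 5 & 6 & 11 & 1 \\
D_i^2 & -3 & -2 & -3 & -2 & -1 &
\end{array} \]
The curve $D_3$ meets $D_1, D_2, D_5$, and $D_5$ also meets $D_4, D_6$. For even $m$, the point $D_3 \cap D_5$ gives the slope $5/12$. For odd $m$, the set $\Phi_{\zeta^m}$ misses $D_3$ and contains $D_5 \cap D_6$, so the slope is $11/26$. These are the two remarkable numbers. Notice that $11/26$ is the ratio of a divisor of even multiplicity.
\end{example}

\section{Degeneration and residues} \label{sec:3}
In this section we realize the equation \eqref{eq:bernstein} in the twisted cohomology of $Y$, and take its residue along $D_0$. We must show that no information is lost in either step. Both statements follow from one result about twisted de Rham complexes, which we present first.

Let $\kappa: X \to \C^n$ be a projective morphism from a smooth variety of dimension $d$, and let $B = \sum_j B_j$ be a simple normal crossing divisor on $X$. We call a line bundle $\cM$ on $X$ \emph{positive} if $\cM - \sum_j b_j B_j$ is $\kappa$-ample for some rational numbers $0 \leq b_j < 1$. Suppose that $\cM^{-1}$ has a flat connection $\nabla$ with logarithmic poles along $B$. We introduce new variables $\xi = (\xi_1, \ldots, \xi_n)$ and twist by the one-form $\theta = \xi_1 \, \dd x_1 + \cdots + \xi_n \, \dd x_n$:
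\begin{equation} \label{eq:complex}
C^\bullet \, = \, \big ( \, \Omega^\bullet_X(\log B) \otimes \cM^{-1}[\xi], \ \nabla + \theta \wedge \, \big ).
\end{equation}
The operators $\xi_j$ and $x_j + \partial_{\xi_j}$ commute with the differential. Hence the Weyl algebra $\cD$ acts on the hypercohomology $\HH^k(X, C^\bullet)$ by
\begin{equation} \label{eq:action}
x_j \, \longmapsto \, x_j + \partial_{\xi_j}, \qquad \partial_{x_j} \, \longmapsto \, - \xi_j.
\end{equation}

\begin{theorem} \label{thm:degen}
If $\cM$ is positive, then $\HH^k(X, C^\bullet) = 0$ for $k < d$, and the natural map
\[ H^0(X, \Omega^d_X(\log B) \otimes \cM^{-1}) \, \longrightarrow \, \HH^d(X, C^\bullet) \]
is injective.
\end{theorem}

The point of this theorem is that there is no condition on the residues of $\nabla$. They disappear when we replace the differential by $\delta \nabla + \theta \wedge$ and let $\delta \to 0$. The limit is the Koszul complex
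\[ K^\bullet \, = \, \big ( \, \Omega^\bullet_X(\log B) \otimes \cM^{-1}[\xi], \ \theta \wedge \, \big ). \]
We need two lemmas to analyze it. The first is the relative form of the logarithmic Akizuki--Nakano vanishing theorem.

\begin{lemma} \label{lem:vanishing}
If $\cM$ is positive, then $H^q(X, \Omega^p_X(\log B) \otimes \cM(-B)) = 0$ for $p + q > d$.
\end{lemma}
\begin{proof}
For a smooth projective variety on which $\cM - \sum_j b_j B_j$ is ample, this is the theorem of \cite{AMPW}, see also \cite{HLWY}. We reduce to that case. A multiple of $\cM - \sum_j b_j B_j$ embeds $X$ in $\PP^N \times \C^n$. Take the closure in $\PP^N \times \PP^n$ and blow up at infinity. This gives a smooth projective $\bar \kappa: \bar X \to \PP^n$, on which the closure of $B$ and the divisor $\bar X \setminus X$ form a simple normal crossing divisor $\bar B$. The hyperplane class of $\PP^N$, rescaled and corrected by a small divisor at infinity, is a $\bar \kappa$-ample extension of $\cM - \sum_j b_j B_j$. It can be written as $\bar \cM - \sum_j b_j \bar B_j$, where $\bar \cM$ extends $\cM$ and the new coefficients also lie in $[0,1)$.

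Apply the projective case to $\bar \cM \otimes \bar \kappa^* \cO(l)$ for $l \gg 0$. By Serre vanishing and the Leray spectral sequence, we get $R^q \bar \kappa_* (\Omega^p_{\bar X}(\log \bar B) \otimes \bar \cM(-\bar B)) = 0$ for $p + q > d$. Now restrict to $\C^n$.
\end{proof}

We view $K^\bullet$ as a complex of vector bundles on $X \times \C^n$. Its hypercohomology groups are finitely generated modules over the ring $R = \C[x,\xi]$ of Krull dimension $2n$. The next lemma is Kashiwara's isotropy argument \cite{Kashiwara76}.

\begin{lemma} \label{lem:support}
The support of the $R$-modules $\HH^k(X, K^\bullet)$ has dimension at most $n$.
\end{lemma}
\begin{proof}
The Koszul complex is exact outside the zero locus $\Sigma \subset X \times \C^n$ of $\theta$, viewed as a section of $\Omega_X^1(\log B)$. So the support lies in the closed set $\Lambda = (\kappa \times {\rm id})(\Sigma)$. If $(y,\xi) \in \Sigma$, then the restriction of $\sum_j \xi_j \dd x_j$ to the stratum of $B$ through $y$ vanishes at $y$. Each irreducible component of $\Lambda$ is dominated by a smooth locally closed subset of $\Sigma$ which lies over a single stratum. The form $\sum_j \xi_j \dd x_j$ pulls back to zero on that subset. By generic smoothness, it vanishes on a dense open subset of the component. Hence $\Lambda$ is isotropic for the symplectic form $\sum_j \dd \xi_j \wedge \dd x_j$, and $\dim \Lambda \leq n$.
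\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degen}]
We start with the limit. Let $\mathsf{K} = {\rm R}\Gamma(X, K^\bullet)$ and $\mathsf{K}^\vee = {\rm RHom}_R(\mathsf{K}, R)$. Grothendieck duality for $\kappa \times {\rm id}$ gives
\[ \mathsf{K}^\vee \, \simeq \, {\rm R}\Gamma \big ( X, (K^\bullet)^\vee \otimes \Omega_X^d \big ) [d-n]. \]
The term of $(K^\bullet)^\vee \otimes \Omega^d_X$ in degree $-p$ is $\Omega_X^{d-p}(\log B) \otimes \cM(-B)[\xi]$. By Lemma \ref{lem:vanishing}, it has no cohomology above degree $p$. Therefore $H^j(\mathsf{K}^\vee) = 0$ for $j > n-d$. The modules $H^j(\mathsf{K}^\vee)$ are supported in codimension at least $n$ by Lemma \ref{lem:support}, so ${\rm Ext}^i_R(H^j(\mathsf{K}^\vee), R) = 0$ for $i < n$. The biduality spectral sequence ${\rm Ext}^i_R(H^j(\mathsf{K}^\vee), R) \Rightarrow H^{i-j}(\mathsf{K})$ now shows that
\begin{equation} \label{eq:koszul}
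\HH^k(X, K^\bullet) \, = \, 0 \qquad \text{for } k < d.
\end{equation}

To lift this to $C^\bullet$, assign the weight $|\beta| + d - p$ to $\xi^\beta$ times a $p$-form. The operator $\theta \wedge$ preserves weights, and $\nabla$ lowers them by one. The terms of weight at most $j$ form a subcomplex $F_j \subset C^\bullet$. We have
\[ F_0 \, = \, \Omega^d_X(\log B) \otimes \cM^{-1}[-d], \qquad \bigcup_j F_j \, = \, C^\bullet, \qquad \bigoplus_j F_j/F_{j-1} \, = \, K^\bullet. \]
By \eqref{eq:koszul} and induction on $j$, we get $\HH^k(X,F_j) = 0$ for $k < d$, and $\HH^d(X,F_{j-1}) \to \HH^d(X,F_j)$ is injective. Hypercohomology on a noetherian space commutes with this union, so both claims follow.
\end{proof}

We return to our resolution $\rho: Y \to \C^n$. For an integral divisor $M = \sum_i M_i D_i$, set
\[ C^\bullet(M) \, = \, \big ( \, \Omega^\bullet_Y(\log D)(-M)[s,\xi], \ \dd + s \dlog f \wedge + \, \theta \wedge \, \big ), \qquad H(M) \, = \, \HH^n(Y, C^\bullet(M)). \]
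Here $s$ is a variable, and the twist is the logarithmic differential of $f^s e^{\xi \cdot x}$. By \eqref{eq:action}, $H(M)$ is a $\cD[s]$-module. It is a direct image of the kind used by Kashiwara and Lichtin to list the candidate roots of $b_f$ \cite{Kashiwara76,Lichtin}. Over $U$, the rule
\[ \xi^\beta \varphi \, \dd x \, \longmapsto \, (-\partial_x)^\beta \bullet (\varphi f^s), \qquad \varphi \in \cO(U)[s], \]
identifies the top cohomology with $\cO(U)[s]f^s$. Indeed, it kills the image of the differential, and modulo that image every $n$-form reduces to one of degree zero in $\xi$. The rule is compatible with \eqref{eq:action}. So restriction to $U$ is a map of $\cD[s]$-modules
\begin{equation} \label{eq:restrict}
H(M) \, \longrightarrow \, \cO(U)[s] f^s.
\end{equation}

\begin{proposition} \label{prop:injective}
If $M = \lceil A \rceil$ for a $\rho$-ample $\Q$-divisor $A$ supported on $D$, then the map \eqref{eq:restrict} is injective.
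\end{proposition}
\begin{proof}
We show that the kernel is $\C[s]$-torsion, and that $H(M)$ has no such torsion.

Let $M'$ be any integral divisor supported on $D$, and let $y_i$ be a local coordinate defining $D_i$. Modulo $y_i$, the logarithmic vector field $y_i \partial_{y_i}$ does not depend on the choice of coordinates. Contraction with it is thus a global operator $\iota$ on the quotient complex $C^\bullet(M')/C^\bullet(M' + D_i)$. By Cartan's formula, the anticommutator of $\iota$ with the differential is multiplication by $N_i s + M'_i$. This nonzero polynomial therefore kills the hypercohomology of the quotient, and with it the kernel of $H(M' + D_i) \to H(M')$. Since $U \hookrightarrow Y$ is affine, the direct limit of the $H(M - lD)$ for $l \to \infty$ is $\cO(U)[s]f^s$. An element of the kernel of \eqref{eq:restrict} dies after finitely many steps, so it is torsion.

Next, fix $\lambda \in \C$. The complex $C^\bullet(M)/(s-\lambda)$ has the form \eqref{eq:complex}, with $X = Y$, $B = D$, $\cM = \cO_Y(M)$ and $\nabla = \dd + \lambda \dlog f$. The line bundle $\cM$ is positive, as $M - A$ has coefficients in $[0,1)$. By Theorem \ref{thm:degen}, the $(n-1)$-st hypercohomology vanishes. The long exact sequence shows that $s - \lambda$ is injective on $H(M)$.
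\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ample}]
Let $M = \lceil A \rceil$ and $\lambda = -\nu_0/N_0$. We have $M_i \leq \nu_i$ for all $i$, and $M_0 = \nu_0$. By \eqref{eq:data}, $\dd x$ is a global section of $\Omega^n_Y(\log D)(-M)$, and it generates this sheaf at the generic point of $D_0$. For $\varphi \in \C[x]$, let $[\varphi] \in H(M)$ be the class of $\varphi \, \dd x$. Its image under \eqref{eq:restrict} is $\varphi f^s$.

Fix $x \in \rho(D_0)$. Clearing denominators in the local version of \eqref{eq:bernstein}, we find $\varphi \in \C[x]$ with $\varphi(x) \neq 0$ and $\mathcal{P} \in \cD[s]$ such that $b_{f,x}(s) \, \varphi f^s = \mathcal{P} \bullet f^{s+1}$. By Proposition \ref{prop:injective}, this identity lifts:
\begin{equation} \label{eq:lifted}
b_{f,x}(s) \cdot [\varphi] \, = \, \mathcal{P} \bullet [f] \qquad \text{in } H(M).
\end{equation}

The connection $\dd + \lambda \dlog f$ on $\cO_Y(-M)$ has residue $M_0 + \lambda N_0 = 0$ along $D_0$. It thus restricts to a flat logarithmic connection on $D_0$. Let $C_0^\bullet$ be the complex \eqref{eq:complex} for this connection, with
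\[ X \, = \, D_0, \qquad B \, = \, (D - D_0)|_{D_0}, \qquad \cM \, = \, \cO_Y(M)|_{D_0}. \]
This $\cM$ is positive: $A|_{D_0}$ is relatively ample, and $M - A$ does not involve $D_0$ because $c_0 = \nu_0$. Setting $s = \lambda$ and taking the Poincar\'e residue along $D_0$ is a morphism of complexes $C^\bullet(M) \to C_0^\bullet[-1]$. It commutes with \eqref{eq:action}, so it induces a $\cD$-linear map
\[ {\rm res}: \, H(M) \, \longrightarrow \, \HH^{n-1}(D_0, C_0^\bullet), \qquad {\rm res}(s \cdot \sigma) \, = \, \lambda \cdot {\rm res}(\sigma). \]
We have ${\rm res}[f] = 0$, since $f$ vanishes on $D_0$. On the other hand, $\varphi$ does not vanish identically on $D_0$, so the residue of $\varphi \, \dd x$ is a nonzero section of $\Omega^{n-1}_{D_0}(\log B) \otimes \cM^{-1}$. By Theorem \ref{thm:degen}, ${\rm res}[\varphi] \neq 0$. Applying ${\rm res}$ to \eqref{eq:lifted} gives $b_{f,x}(\lambda) = 0$.
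\end{proof}

\begin{example} \label{ex:ample}
For the curve in Example \ref{ex:curve}, the divisor
\[ A \, = \, \tfrac{8}{5} D_1 + \tfrac{49}{20} D_2 + 5 D_3 + \tfrac{21}{4} D_4 + 11 D_5 + D_6 \]
has degrees $\frac{1}{5}, \frac{1}{10}, \frac{1}{20}, \frac{1}{2}, \frac{1}{4}$ on $D_1, \ldots, D_5$. Theorem \ref{thm:ample} gives the roots $-5/12$, $-11/26$ and $-1$. No admissible $A$ has $c_4 = \nu_4$, since $A \cdot D_4 = c_5 - 2c_4$ would be negative. Accordingly, $-6/13$ is not a root: the monodromy has no eigenvalue of order $13$.
\end{example}

\section{Fixed points and log canonical models} \label{sec:4}
We now construct the ample divisor needed in Theorem \ref{thm:ample}. By a theorem of Odaka and Xu \cite[Theorem 1.1]{OX}, the pair $(\C^n, V(f))$, with reduced boundary, has a \emph{log canonical model}. This is a projective birational morphism $\pi: Z \to \C^n$ from a normal variety, an isomorphism over $U$, such that for $\Delta = \pi^{-1}(V(f))_{\rm red}$,
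\[ (Z,\Delta) \text{ is log canonical} \qquad \text{and} \qquad K_Z + \Delta \text{ is $\pi$-ample}. \]
The \emph{boundary divisors} of $Z$ are the components of $\Delta$.

Let $\mu: Y \to Z$ be a log resolution of $(Z,\Delta)$, obtained by blowing up centers of codimension at least two above $\Delta$. There is an effective $\mu$-exceptional divisor $F_Y$ such that $-F_Y$ is $\mu$-ample. Throughout this section, we use the log resolution $\rho = \pi \circ \mu$ of $f$. We trivialize $K_{\C^n}$ by $\dd x$, so that $K_Y + D = \sum_i \nu_i D_i$, and $K_Z + \Delta$ is the pushforward of this divisor. Log canonicity means that
\begin{equation} \label{eq:discrepancy}
\mu^*(K_Z + \Delta) \, = \, \sum_{i \in J} (\nu_i - a_i) \, D_i, \qquad a_i \geq 0.
\end{equation}
We have $a_i = 0$ when $D_i$ is the strict transform of a boundary divisor of $Z$.

\begin{corollary} \label{cor:lcroot}
If $D_0$ is the strict transform of a boundary divisor of $Z$, then $-\nu_0/N_0$ is a root of $b_{f,x}$ for every $x \in \rho(D_0)$.
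\end{corollary}
\begin{proof}
For small rational $\ve > 0$, apply Theorem \ref{thm:ample} to $A = \mu^*(K_Z + \Delta) - \ve F_Y$.
\end{proof}

By Proposition \ref{prop:formula}, Theorem \ref{thm:model} is a statement about the fixed points of $g$. The divisor which attains the minimum in \eqref{eq:formula} might be contracted by $\mu$. The key is that a fixed point of $g$ above $Z$ cannot lie on a boundary divisor of small ratio, unless there is a fixed point on a divisor of small ratio above $Y$ as well.

\begin{proposition} \label{prop:key}
Let $y \in \Phi_g$, $p = \mu(y)$ and $r \in \Q$. If a boundary divisor of $Z$ through $p$ has ratio less than $r$, then $\Phi_g \cap \mu^{-1}(p)$ meets a divisor $D_i$ of ratio less than $r$.
\end{proposition}

We will find the fixed point with the following form of the Lefschetz theorem \cite{BFQ}. If an automorphism $g$ of finite order of a projective scheme $Q$ has no fixed point, then
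\begin{equation} \label{eq:lefschetz}
\sum_i (-1)^i \, {\rm tr} \big (g \, | \, H^i(Q, \mathcal{F}) \big ) \, = \, 0
\end{equation}
for every equivariant coherent sheaf $\mathcal{F}$. The next lemma produces a sheaf for which this sum is one.

\begin{lemma} \label{lem:fixed}
Let $h: W \to X$ be a projective birational morphism from a smooth variety to a normal quasi-projective variety, equivariant for an automorphism $g$ of finite order. Let $p \in X$ be a fixed point whose maximal ideal satisfies $\mathfrak{m} \cO_W = \cO_W(-P)$ for a divisor $P$. Let $\Xi$ be a $g$-invariant $\Q$-divisor on $W$ with the following properties:
\begin{enumerate}
\item the supports of $\Xi$ and $P$ form a simple normal crossing divisor,
\item $-(K_W + \Xi)$ is $h$-ample,
\item among the components of $\Xi$ meeting $h^{-1}(p)$, the largest coefficient is $1$, and those with a negative coefficient are $h$-exceptional.
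\end{enumerate}
Then $g$ fixes a point of $h^{-1}(p)$ on a component of $\Xi$ with coefficient $1$.
\end{lemma}
\begin{proof}
Shrink $X$ to an invariant affine neighborhood of $p$ over which all components of $\Xi$ meet $h^{-1}(p)$. Let $T$ be the sum of the components with coefficient $1$. If one of them lies in $h^{-1}(p)$, we slightly lower the coefficients of those that do not. This preserves the hypotheses. We are left with two cases:
\[ \text{(a)} \ \ T \leq P, \qquad \qquad \text{(b)} \ \ \text{$T$ and $P$ have no common component.} \]
Let $c = 0$ in case (a), and let $c \geq 0$ be any rational number in case (b). We set $L_c = T - \lfloor \Xi + cP \rfloor$. For small $\delta > 0$,
\[ L_c - T \, = \, K_W + \lceil -(K_W + \Xi) - cP \rceil, \qquad L_c \, = \, K_W + \lceil -(K_W + \Xi) + \delta T - cP \rceil. \]
Since $-P$ is $h$-nef, both $\Q$-divisors which are rounded up here are $h$-ample. By the relative Kawamata--Viehweg vanishing theorem \cite[Theorem 1-2-3]{KMM}, $\cO_W(L_c - T)$ and $\cO_W(L_c)$ have no higher cohomology. Hence $\cO_T(L_c)$ has no higher cohomology either, and
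\[ I_c \, = \, H^0(T, \cO_T(L_c)) \]
is a quotient of $H^0(W, \cO_W(L_c))$. By the third hypothesis, $L_0$ is effective and exceptional, and it shares no component with $T$. So $H^0(W, \cO_W(L_0)) = \cO(X)$. It follows that $I_0$ is a nonzero equivariant quotient of $\cO(X)$, generated by the image of $1$.

In case (a), we set $Q = T$ and $\mathcal{F} = \cO_T(L_0)$. In case (b), the $I_c$ form a decreasing family of submodules of $I_0$. The divisor $T$ meets the support of $P$. The image of $1$ vanishes to finite order along this intersection, so it is not in $I_c$ for large $c$. Let $c > 0$ be the smallest value with $I_c \neq I_0$, and let $c' < c$ be close to $c$. Then $E = L_{c'} - L_c$ is a reduced divisor with $E \leq P$. We set $Q = T \cap E$ and $\mathcal{F} = \cO_Q(L_{c'})$. The exact sequence
\[ 0 \, \longrightarrow \, \cO_T(L_c) \, \longrightarrow \, \cO_T(L_{c'}) \, \longrightarrow \, \mathcal{F} \, \longrightarrow \, 0 \]
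shows that $H^0(Q,\mathcal{F}) = I_0/I_c$, and that $\mathcal{F}$ has no higher cohomology.

In both cases, $Q$ is an invariant closed subscheme of $T$ with $\mathfrak{m} \cO_Q = 0$. In particular, it is projective. The space $H^0(Q,\mathcal{F})$ is a nonzero equivariant quotient of $\cO(X)/\mathfrak{m}$, so it is the trivial one-dimensional representation. The sum in \eqref{eq:lefschetz} equals one, and $g$ has a fixed point in $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $Z'$ be the normalization of $Z$ in $U'$. A fixed point of $g$ in $Y'$ above $y$ maps to a fixed point $p' \in Z'$ above $p$. We replace $Z'$ and $Y'$ by their connected components through these points. Blowing up $g$-invariant centers of codimension at least two above $D$ \cite{KollarRes}, we obtain a $g$-equivariant resolution $W \to Y'$ with two properties. The reduced preimage $D_W = \sum_j W_j$ of $D$ has simple normal crossings, and the ideal of $p'$ becomes invertible on $W$. We write
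\[ h: W \to Z', \qquad q: W \to Y, \qquad \psi = \mu \circ q: W \to Z. \]
Combining $q^*F_Y$ with the exceptional divisors of the blow-ups gives an effective, $g$-invariant, $h$-exceptional divisor $F = \sum_j F_j W_j$ such that $-F$ is $h$-ample.

We define numbers $N'_j, \nu'_j, a'_j$ as in \eqref{eq:data} and \eqref{eq:discrepancy}:
\[ \dv(f) = \sum_j N'_j W_j, \quad \dv(\dd x) = \sum_j (\nu'_j - 1) W_j, \quad \psi^*(K_Z + \Delta) = \sum_j (\nu'_j - a'_j) W_j. \]
Logarithmic $n$-forms on $Y$ pull back to logarithmic $n$-forms on $W$. This means that
\begin{equation} \label{eq:logram}
\sum_j \nu'_j \, W_j \, \geq \, q^* \sum_i \nu_i \, D_i.
\end{equation}
In particular, $\nu'_j > 0$, and $a'_j \geq 0$ by \eqref{eq:discrepancy}. Suppose that $W_j$ is not $h$-exceptional. Then it lies over the strict transform $D_i$ of a boundary divisor of $Z$. The pair $(N'_j,\nu'_j)$ is $(N_i,\nu_i)$ times the ramification index, and $a'_j = F_j = 0$.

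Let $J'$ index the $W_j$ which meet $h^{-1}(p')$. By assumption, a boundary divisor of $Z$ through $p$ has ratio $r_0 < r$. As $G$ acts transitively on the points above $p$, some divisor above it passes through $p'$. Hence there is an index $j_0 \in J'$ with $a'_{j_0} = F_{j_0} = 0$ and $\nu'_{j_0} = r_0 N'_{j_0}$. Choose positive rational numbers $\ve$ and $\eta$ such that, for all $j$,
\begin{equation} \label{eq:choices}
\ve \, (\nu'_j + N'_j) \, < \, 1, \qquad \eta \, F_j \, < \, \ve \cdot \min(1, r - r_0).
\end{equation}
We set
\[ w_j \, = \, (1-\ve) \, a'_j + \ve \, (\nu'_j - \lambda N'_j) - \eta \, F_j, \qquad \Xi \, = \, \sum_j (1 - w_j) \, W_j, \]
where $\lambda$ is the unique rational number for which $\min_{j \in J'} w_j = 0$. The inequality $w_{j_0} \geq 0$ gives $\lambda \leq r_0$. The equality $w_j = 0$ for some $j$, together with \eqref{eq:choices}, gives $\lambda > -1$.

We check the hypotheses of Lemma \ref{lem:fixed} for $h: W \to Z'$ and $p'$. The divisor $\Xi$ is $g$-invariant, and the first hypothesis holds because $h^{-1}(p') \subset D_W$. The second follows from
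\[ K_W + \Xi \, = \, (1-\ve) \, \psi^*(K_Z + \Delta) + \ve \lambda \dv(f) + \eta \, F, \]
as the first two terms are pulled back from $Z'$. For the third, the largest coefficient over $J'$ is $1$ by the choice of $\lambda$. If $W_j$ is not exceptional, then $w_j = \ve(\nu'_j - \lambda N'_j) < 1$ by \eqref{eq:choices}, so its coefficient is positive.

The lemma yields a fixed point $z \in h^{-1}(p')$ on a divisor $W_j$ with $w_j = 0$. This divisor satisfies
\[ \frac{\nu'_j}{N'_j} \, \leq \, \lambda + \frac{\eta \, F_j}{\ve N'_j} \, < \, r_0 + (r - r_0) \, = \, r. \]
The image of $z$ in $Y'$ is fixed by $g$, so $q(z) \in \Phi_g \cap \mu^{-1}(p)$. Subtracting $r \dv(f)$ from both sides of \eqref{eq:logram}, we see that $q^* \sum_i (\nu_i - r N_i) D_i$ has a negative coefficient along $W_j$. Therefore some $D_i$ through $q(z)$ has $\nu_i < r N_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
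Let $r = r(S,g)$. By Proposition \ref{prop:formula}, there is a point $y \in \Phi_g \cap \rho^{-1}(S)$ on a divisor $D_1$ of ratio $r$. Let $p = \mu(y)$. Since $\mu^{-1}(p) \subset \rho^{-1}(S)$, formula \eqref{eq:formula} and Proposition \ref{prop:key} show that every boundary divisor of $Z$ through $p$ has ratio at least $r$.

Suppose that all these ratios are larger than $r$. Then there is a rational $r' > r$ for which the $\Q$-Cartier divisor $K_Z + \Delta - r' \dv(f)$ is effective near $p$. Its pullback to $Y$ is effective near $y$. But by \eqref{eq:discrepancy}, the coefficient of $D_1$ in this pullback is $\nu_1 - a_1 - r' N_1 < 0$. This contradiction shows that some boundary divisor through $p$ has ratio $r$. Its image in $\C^n$ contains $\pi(p) \in S$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cover}]
Theorem \ref{thm:cover} follows from Theorem \ref{thm:model} and Corollary \ref{cor:lcroot}. By Corollary \ref{cor:kummer}, Theorem \ref{thm:main} is the special case of a Kummer cover.
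\end{proof}

\section{Examples and $p$-adic integrals} \label{sec:5}
Our theorems turn dimension counts for arcs into roots of $b_f$. We illustrate this twice, and then state the consequence for Igusa's zeta function.

\begin{example}[Any number of variables] \label{ex:higher}
Fix integers $d > n \geq 2$ and $k \geq 2$. Let $f = u^k + v$, where $u$ and $v$ are general forms of degrees $d$ and $kd+1$, and let $S = \{0\}$. Consider the arcs with
\[ \ord_t \gamma = a \geq 1, \qquad \ord_t u(\gamma) = ad + b, \qquad \ord_t v(\gamma) = a(kd+1) + c. \]
As $uv = 0$ has simple normal crossings in $\PP^{n-1}$, they form a set of codimension $na + b + c$, if there are any. When $kb < a + c$, we have $m = k(ad+b)$, and the codimension is at least $mn/(kd)$. Otherwise, $m = a(kd+1) + c + j$, where $j \geq 0$ is the order of cancellation between $u^k$ and $v$. Such a cancellation requires $kb = a + c$ and imposes $j$ more conditions. In this second case, the codimension is at least
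\[ na + \frac{a+c}{k} + c + j \, \geq \, \frac{kn+1}{k(kd+1)} \cdot m. \]
Both bounds are sharp up to a constant. For the first, take $k \mid m$, $c = 0$ and $0 \leq b < d$. For the second, take $a = kb$, $c = 0$ and $j$ bounded. The first slope is the smaller one because $d > n$, but it only occurs for $k \mid m$. By Theorem \ref{thm:main},
\[ b_{f,0} \Big ( -\frac{n}{kd} \Big ) \, = \, b_{f,0} \Big ( -\frac{kn+1}{k(kd+1)} \Big ) \, = \, 0. \]
For $(n,k,d) = (3,2,4)$, these roots are $-3/8$ and $-7/18$.
\end{example}

\begin{example}[A different cover] \label{ex:twofactors}
Let $f_0$ be the polynomial from Example \ref{ex:curve}, and let $f = x_1 f_0$ and $S = \{0\}$. The same blow-ups resolve $f$ over the origin. The multiplicities of $D_1, \ldots, D_5$ become $5, 7, 14, 15, 30$. Since $\gcd(N_1,N_3) = 1$, the only remarkable number is the log canonical threshold $5/14$. Now take the cover $z^2 = f_0$, and let $g$ be its involution. The arcs with monodromy $g$ are those along which $f_0$ has odd order, and $\Phi_g = D_4 \cup D_6$. Formula \eqref{eq:formula} gives $r(S,g) = 11/30$. Theorem \ref{thm:cover} yields the additional root $-11/30$.
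\end{example}

Suppose now that $f$ has algebraic coefficients. For a prime $\mathfrak{p}$ of a number field containing them, let $\cO_{\mathfrak p}$ be the completed local ring and let $q$ be the cardinality of its residue field. We write $v_m$ for the Haar measure of $\{ x \in \cO_{\mathfrak p}^n : \ord_{\mathfrak p} f(x) = m \}$. Igusa's zeta function is $\sum_m v_m \, q^{-ms}$. The next statement locates the largest pole of its part on any arithmetic progression.

\begin{corollary} \label{cor:padic}
There is a number field containing the coefficients of $f$ such that the following holds for almost all of its primes. For all integers $e \geq 1$ and $\ell$, the series
\[ \sum_{m \geq 1, \ m \equiv \ell \bmod e} v_m \, q^{-ms} \]
is either zero, or its abscissa of convergence is a root of $b_f$.
\end{corollary}
\begin{proof}
Choose a number field over which a log resolution and all connected components of its strata are defined. For almost all primes, the resolution has good reduction. By the Lang--Weil estimate, we may also assume that every nonempty stratum has a point over the residue field. Denef's computation \cite{Denef} gives
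\[ v_m \, = \, q^{-n} \sum_{I \subset J} \# D_I^\circ(\mathbb{F}_q) \, (q-1)^{|I|} \sum_{k} q^{-\sum_i k_i \nu_i}, \]
where $k$ runs over the vectors in $\Z_{>0}^I$ with $\sum_i k_i N_i = m$. All terms are nonnegative. A nonempty stratum $D_I^\circ \subset D$ contributes to our series if and only if it lies in $\Phi_{\zeta^\ell}$ for the cover $z^e = f$. For real $s$, its contribution converges if and only if $\nu_i + s N_i > 0$ for all $i \in I$. By \eqref{eq:formula}, the abscissa of convergence of a nonzero series is $-r(V(f),\zeta^\ell)$. This is a root of $b_f$ by Theorem \ref{thm:cover}.
\end{proof}

\end{document}
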